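\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsfonts,amssymb,amsmath}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ceil}[1]{\lceil #1\rceil}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\dig}{dig}
\DeclareMathOperator{\val}{val}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]

\begin{document}
\title{Corner-Free Sets and Exactly-$N$ Protocols beyond Rankin's Exponent\\ using Nested Joint Extractions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the Exactly-$N$ problem, $k$ players each have an integer on their forehead and must decide whether these integers sum to $N$. Its deterministic communication complexity is governed by the density of the largest subset of $\{1,\dots,N\}^{k-1}$ without a corner. The best known protocols use $O((\log N)^{1/\ceil{\log k}})$ bits. This exponent comes from Rankin's 1961 construction of progression-free sets, and later work has improved only the constant in front of it. In this paper we improve the exponent for every $k\ge4$. We give an explicit protocol with $O((\log N)^{1/(k-1)})$ bits, and hence corner-free subsets of $\{1,\dots,N\}^r$ of density $2^{-O((\log N)^{1/r})}$ in every dimension~$r$. The lower bounds for the Hales-Jewett theorem and for the simplex removal lemma improve accordingly.

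Our construction is organized as a sequence of extractions; to reduce the dependence on $k$ we perform them jointly, as in the analysis of rectangular matrix multiplication by Le Gall and Urrutia. A joint extraction also gives progress for three players: we obtain planar corner-free sets of density $2^{-(c+o(1))\sqrt{\log N}}$ with $c<1.289$, where Green had $c\approx1.822$, and corner-free subsets of $\Z_2^n\times\Z_2^n$ of size $\Omega(3.464^n)$, where the previous base was $3.391$.
\end{abstract}

\section{Introduction}
\subsection{Background}
The number-on-forehead model, introduced by Chandra, Furst and Lipton in 1983 \cite{CFL}, is one of the central models of communication complexity. There are $k$ players and $k$ inputs $x_1,\dots,x_k$. Player $i$ sees every input except $x_i$, and the players communicate by writing on a common board. The first problem studied in this model was \emph{Exactly-$N$}: given $x_1,\dots,x_k\in\{0,\dots,N\}$, decide whether $x_1+\dots+x_k=N$. With shared randomness a constant number of bits suffices. We denote by $D_k(N)$ the number of bits needed by a deterministic protocol. All logarithms are in base two.

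This quantity is tied to a classical question of additive combinatorics. A \emph{corner} in $\Z^r$ is a set
\[
\{v,\ v+\delta e_1,\ \dots,\ v+\delta e_r\}\qquad\text{with }\delta\neq0,
\]
where $e_1,\dots,e_r$ is the standard basis. Write $[N]=\{1,\dots,N\}$ and let $s_r(N)$ be the largest size of a corner-free subset of $[N]^r$. The multidimensional Szemer\'edi theorem \cite{FK} amounts to the statement $s_r(N)=o(N^r)$. For fixed $k$, upper bounds on $D_k(N)$ and lower bounds on $s_{k-1}(N)$ are essentially equivalent \cite{CFL}.

A set of integers without $k$-term arithmetic progressions gives a corner-free set of comparable density in dimension $k-1$. Chandra, Furst and Lipton used Behrend's construction \cite{Behrend} in this way to show that $D_3(N)=O(\sqrt{\log N})$. Rankin's construction \cite{Rankin} gives more generally (see \cite{BGG})
\begin{equation}\label{eq:rankin}
D_k(N)=O\big((\log N)^{1/\ceil{\log k}}\big).
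\end{equation}
In 2021, Linial and Shraibman \cite{LS} showed that working with corners directly gives a better constant for $k=3$, and Green \cite{Green} lowered this constant further. Table \ref{table:three} lists these results. Hambardzumyan, Pitassi, Sherif, Shirley and Shraibman \cite{HPSSS} then improved the constant in \eqref{eq:rankin} for $k>3$. Behrend's bound for three-term progressions has also been improved recently \cite{EHPS,ER}. To our knowledge, none of these works changes the exponent in \eqref{eq:rankin} for any $k$, and Green's constant is the best known for $k=3$.

It has thus remained open whether Rankin's exponent is the right one for corners. The first case of this question is whether four players can solve Exactly-$N$ with $o(\sqrt{\log N})$ bits.

\begin{table}[ht]
\centering
\begin{tabular}{|l|l|}
\hline
Constant $c$ & Reference\\
\hline
$2\sqrt2=2.828\ldots$ & Behrend \cite{Behrend}; Chandra, Furst and Lipton \cite{CFL}\\
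$2\sqrt{\log e}=2.402\ldots$ & Linial and Shraibman \cite{LS}\\
$2\sqrt{2\log(4/3)}=1.822\ldots$ & Green \cite{Green}\\
$2\sqrt{\log(4/3)}=1.288\ldots$ & Theorem \ref{th:plane}\\
\hline
\end{tabular}
\caption{Bounds of the form $s_2(N)\ge N^2\,2^{-(c+o(1))\sqrt{\log N}}$.}\label{table:three}
\end{table}

Corners are also studied in finite abelian groups $G$, where a corner is a set of the form $\{(u,v),(u+\delta,v),(u,v+\delta)\}\subseteq G\times G$ with $\delta\ne0$. Christandl, Fawzi, Ta and Zuiddam \cite{CFTZ} used combinatorial degenerations, a tool from fast matrix multiplication, to find corner-free sets of size $39^{n/3-o(n)}$ for $G=\Z_2^n$ and of size $7^{n-o(n)}$ for $G=\Z_3^n$.

\subsection{Our results}
We show that Rankin's exponent is not the right one for any $k\ge4$.

\begin{theorem}\label{th:main}
There is an absolute constant $C$ such that, for all $k\ge3$ and $N\ge2$,
\[
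D_k(N)\le C\,2^k\,k\log k\cdot(\log N)^{1/(k-1)}.
\]
Moreover, for every $r\ge2$ there is a constant $C_r$ such that, for all $N\ge2$,
\[
s_r(N)\ge N^r\,2^{-C_r(\log N)^{1/r}}.
\]
\end{theorem}

The protocol is explicit, and for fixed $k$ the players run in time polynomial in $\log N$. The exponent $1/t$, which required $2^{t-1}+1$ players in \eqref{eq:rankin}, is now reached with $t+1$ players. Table \ref{table:exp} compares the two bounds.

\begin{table}[ht]
\centering
\begin{tabular}{|l|c|c|c|c|c|c|c|}
\hline
Number of players $k$ & 3&4&5&6&8&16&32\\
\hline
Previous exponent \cite{Rankin,BGG,HPSSS} & $1/2$&$1/2$&$1/3$&$1/3$&$1/3$&$1/4$&$1/5$\\
Theorem \ref{th:main} & $1/2$&$1/3$&$1/4$&$1/5$&$1/7$&$1/15$&$1/31$\\
\hline
\end{tabular}
\caption{Exponent of $\log N$ in the upper bounds on $D_k(N)$.}\label{table:exp}
\end{table}

For three players the exponent stays at $1/2$, but we gain a factor $\sqrt2$ on Green's constant.

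\begin{theorem}\label{th:plane}
Let $c=2\sqrt{\log(4/3)}<1.289$. Then
\[
s_2(N)=\Omega\left(\frac{N^2}{2^{c\sqrt{\log N}}\log N}\right)
\qquad\text{and}\qquad
D_3(N)\le c\sqrt{\log N}+O(\log\log N).
\]
\end{theorem}

The same argument applies in groups of bounded exponent.

\begin{theorem}\label{th:groups}
For every fixed $m\ge2$, the set $\Z_m^n\times\Z_m^n$ has a corner-free subset of size at least $\big(\frac{\sqrt3}{2}m^2\big)^{n-o(n)}$.
\end{theorem}

Compared with \cite{CFTZ}, the base increases from $3.391\ldots$ to $3.464\ldots$ for $m=2$, and from $7$ to $7.794\ldots$ for $m=3$.

We do not prove that the exponent $1/(k-1)$ is optimal. For three players the lower bound $(\log N)^{\Omega(1)}$ is due to Jaber, Liu, Lovett, Ostuni and Sawhney \cite{JLLOS}, and we know of no matching lower bound for any $k\ge3$. Our constructions also say nothing new about progression-free sets, since the reduction mentioned above goes in one direction only.

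\paragraph{Applications of our results.}
A \emph{combinatorial line} in $[k]^n$ is a set of $k$ words obtained by fixing the letters outside a nonempty set of positions and writing the same letter $i\in[k]$ in all these positions. Polymath \cite{Polymath} derived line-free sets of density $2^{-O((\log n)^{1/\ceil{\log k}})}$ from Rankin's construction. We obtain the following improvement.

\begin{corollary}\label{cor:HJ}
For fixed $k\ge3$, the set $[k]^n$ can be colored with $2^{O((\log n)^{1/(k-1)})}$ colors so that no combinatorial line is monochromatic. In particular it has a line-free subset of density $2^{-O((\log n)^{1/(k-1)})}$, and the Hales-Jewett number for $k$ letters and $t$ colors is $2^{\Omega((\log t)^{k-1})}$.
\end{corollary}

A \emph{simplex} in an $r$-uniform hypergraph is a set of $r+1$ vertices whose $r$-subsets are all edges. The usual passage from corners to hypergraphs (see \cite{Solymosi}) gives our second application.

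\begin{corollary}\label{cor:removal}
For fixed $r\ge2$, there are $r$-uniform hypergraphs with $n$ vertices and at least $n^r\,2^{-O((\log n)^{1/r})}$ edges in which every edge lies in exactly one simplex.
\end{corollary}

These hypergraphs have simplex density $O(1/n)$, and destroying all their simplices takes a constant fraction of their edges. So a hypergraph can be $\epsilon$-far from simplex-free and have simplex density only $2^{-\Omega(\log^r(1/\epsilon))}$.

\subsection{Overview of our approach}
\paragraph{Protocols as extractions.}
Consider the tensor that has one variable for each possible view of each player, and one monomial for each input, namely the product of the $k$ views. For $k=3$ this is the matrix multiplication tensor. Fixing a transcript sets to zero the variables whose view disagrees with that transcript. When a correct protocol for Exactly-$N$ accepts, the surviving monomials share no variable. A protocol is thus a way to extract a direct sum by zeroing variables, which is also the task of the laser method \cite{CW}. The proofs below do not need the language of tensors.

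To reduce the dependence on $k$, we take the idea of treating terms jointly from Le Gall and Urrutia \cite{LU}. In their analysis of the fourth power of the Coppersmith-Winograd tensor, the terms left by one extraction are submitted to a further extraction. This further extraction is \emph{joint}: it handles all the terms at once, so that a single global constraint replaces one constraint per term.

\paragraph{Overview of the previous protocols.}
Let $L=\log N$ and cut each input into $d$ digits. As in \cite{LS,HPSSS}, one player announces the carries with $O(d)$ bits. It then remains to decide whether a sum of vectors $w=z_1+\dots+z_k\in\Z^d$ vanishes. Following Behrend, it suffices to test the single number $\|w\|^2=\sum_{a,b}\ip{z_a}{z_b}$, which has about $2L/d$ bits.

Rankin's idea is to repeat this step on the new number. However, its summands depend on two inputs each. After one more step they depend on four inputs, then on eight, and no player can evaluate a summand that depends on all $k$ inputs. The repetition therefore ends after about $\log k$ steps.

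\paragraph{Overview of our protocol.}
We never form $\|w\|^2$. We use instead the equivalence
\begin{equation}\label{eq:split}
w=0\iff\ip{z_a}{w}=0\ \text{ for every }a\in[k],
\end{equation}
which holds because the numbers $\ip{z_a}{w}$ add up to $\|w\|^2$. All players other than $a$ see $z_a$. For them, the test $\sum_b\ip{z_a}{z_b}=0$ is an ordinary instance of the original problem, with $k-1$ players and numbers of about $2L/d$ bits. Each step now costs one player. For example, four players can take $d=L^{1/3}$ and reach four three-player instances of length $O(L^{2/3})$, each of which is solved with $O(L^{1/3})$ bits.

The splitting \eqref{eq:split} is the new ingredient, and it is what improves the exponent. Applied term by term, it creates $k!/2$ instances. We extract jointly from all the terms held by the same set of players, which reduces their number to $O(k2^k)$.

\paragraph{Overview of the case of three players.}
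Green's construction avoids carries by imposing a condition on each digit separately, and loses a factor $3/4$ per digit. We impose one global condition, namely that the vector of digits lies in a Euclidean ball, and lose only $\sqrt3/2$ per digit. Hunter \cite{Hunter} obtained this same gain for the triangle removal lemma, and noted that his construction does not give new bounds for corners. The obstacle is that the integer points of a ball do not form a system of digits. We remove it by the hashing and pruning step of Coppersmith and Winograd \cite{CW}, used here much as in the Minkowski-Hlawka averaging argument for lattices.

\section{Preliminaries}\label{sec:prelim}
\subsection{General notations and definitions}
We write $\ip{\cdot}{\cdot}$ and $\|\cdot\|$ for the Euclidean inner product and norm. The \emph{transcript} is the content of the board. In our protocols the order of the speakers and the lengths of the messages depend only on $k$ and $N$, and the answer can be read from the final transcript.

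The following definition describes the intermediate problems created by our protocol.

\begin{definition}\label{def:term}
Fix the transcript written so far, and let $P\subseteq[k]$ with $|P|\ge2$. A \emph{term on $P$} of \emph{dimension} $m$ and \emph{height} $B$ is a family $(y_b)_{b\in P}$, where $y_b$ is a function of $x_b$ and of $(x_a)_{a\notin P}$ with values in $\{-B,\dots,B\}^m$. The term is \emph{null} on a given input if $\sum_{b\in P}y_b=0$. A term of dimension one is called \emph{scalar}.
\end{definition}

The functions $y_b$ may depend on the transcript, and they are known to everybody. A player $c\in P$ can therefore compute the value of $y_b$ for every $b\in P\setminus\{c\}$. Exactly-$N$ asks whether the scalar term
\begin{equation}\label{eq:start}
(x_1-N,\ x_2,\ \dots,\ x_k)
\end{equation}
on $[k]$, which has height $N$, is null.

\subsection{Protocols and colorings}
Let $H_k(N)=\{x\in\{0,\dots,N\}^k \mid x_1+\dots+x_k=N\}$. A \emph{star} is a subset of $H_k(N)$ of the form $\{x+\delta e_1,\dots,x+\delta e_k\}$ with $x\in\Z^k$ and $\delta\ne0$. We recall the following fact from \cite{CFL}, with its proof.

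\begin{proposition}\label{prop:color}
The set $H_k(N)$ can be colored with at most $2^{D_k(N)}$ colors so that no star is monochromatic.
\end{proposition}
\begin{proof}
Color each point by its transcript in an optimal protocol. Suppose that the points $x+\delta e_i$ of a star all have the transcript $\tau$. Each coordinate of $x$ is a coordinate of one of these points, so $x$ is a valid input. Player $i$ has the same view on $x$ and on $x+\delta e_i$. By induction on the number of messages, the transcript on $x$ is $\tau$ as well. The protocol then accepts $x$, although its coordinates sum to $N-\delta\neq N$.
\end{proof}

\section{First extraction}\label{sec:first}
This section turns a scalar term into a term of larger dimension and much smaller height. It is the announcement of carries from \cite{LS,HPSSS}, written for the terms of Definition \ref{def:term}.

Let $(y_b)_{b\in P}$ be a scalar term of height $B\ge1$ and let $d\ge2$. Put $q=\floor{B^{1/d}}+1$, so that $q\ge2$ and $q^d>B$. For an integer $y$ with $|y|\le B$, let $\dig(y)\in\Z^d$ be the vector of the digits of $|y|$ in base $q$, multiplied by the sign of $y$. For $t=(t_0,\dots,t_{d-1})\in\Z^d$, let $\val(t)=\sum_it_iq^i$. The map $\val$ is linear, we have $\val(\dig(y))=y$, and the entries of $\dig(y)$ are at most $q-1$ in absolute value.

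\paragraph{The extraction.}
Let $\ell=\min P$. Player $\ell$ computes $\hat y=-\sum_{b\in P\setminus\{\ell\}}y_b$ and the vector
\[
t=\begin{cases}
\dig(\hat y)+\sum_{b\in P\setminus\{\ell\}}\dig(y_b)&\text{if }|\hat y|\le B,\\
0&\text{otherwise.}
\end{cases}
\]
In both cases $\val(t)=0$ and $|t_i|\le k(q-1)$ for all $i$. Player $\ell$ announces $t$, and we set
\[
z_\ell=\dig(y_\ell)-t,\qquad z_b=\dig(y_b)\quad\text{for }b\in P\setminus\{\ell\}.
\]
Since $t$ is now part of the transcript, $(z_b)_{b\in P}$ is a term on $P$. It has dimension $d$ and height $(k+1)(q-1)$.

If $(y_b)$ is null, then $\hat y=y_\ell$, so $t=\sum_{b\in P}\dig(y_b)$ and $(z_b)$ is null. Conversely, we always have $\val(\sum_bz_b)=\sum_by_b$, so $(y_b)$ is null whenever $(z_b)$ is null.

\paragraph{Length of the message.}
For $0\le i\le d$ define $\gamma_i=q^{-i}\sum_{j<i}t_jq^j$. Because $\val(t)=0$, each $\gamma_i$ is an integer and $\gamma_0=\gamma_d=0$. Moreover
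\[
|\gamma_i|\le q^{-i}\,k(q-1)\sum_{j<i}q^j<k
\qquad\text{and}\qquad t_i=q\gamma_{i+1}-\gamma_i\quad(i<d).
\]
To announce $t$ it is thus enough to write $\gamma_1,\dots,\gamma_{d-1}$, using $\ceil{\log(2k)}$ bits for each.

\paragraph{Final statement.}
We have proved the following.

\begin{theorem}\label{th:first}
Let $d\ge2$. With at most $d\ceil{\log(2k)}$ bits of communication, a scalar term on $P$ of height $B\ge1$ can be replaced by a term on $P$ of dimension $d$ and height $(k+1)\floor{B^{1/d}}$. The new term is null on the players' input if and only if the old one is.
\end{theorem}

\section{Second extraction}\label{sec:second}
We now return from vectors to scalars, without any communication, at the price of one player. Subsection \ref{sub:single} treats one term, and Subsection \ref{sub:joint} treats together all the terms on the same set of players.

\subsection{Splitting a single term}\label{sub:single}
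Let $(z_b)_{b\in P}$ be a term of dimension $m$ and height $h$, where $|P|\ge3$, and write $w=\sum_{b\in P}z_b$. For $a\in P$ and $b\in P\setminus\{a\}$ define
\begin{equation}\label{eq:child}
y^{(a)}_b=\begin{cases}
\ip{z_a}{z_b}+\ip{z_a}{z_a}&\text{if }b=\min(P\setminus\{a\}),\\
\ip{z_a}{z_b}&\text{otherwise.}
\end{cases}
\end{equation}
The number $y^{(a)}_b$ depends only on $x_b$, on $x_a$ and on the inputs with index outside $P$. Since $a$ lies outside $P\setminus\{a\}$, the family $y^{(a)}=(y^{(a)}_b)_{b\in P\setminus\{a\}}$ is a scalar term on $P\setminus\{a\}$. It has height $2mh^2$, and
\[
\sum_{b\in P\setminus\{a\}}y^{(a)}_b=\ip{z_a}{w}.
\]
If $w=0$, then all the terms $y^{(a)}$ are null. If all of them are null, then
\[
\|w\|^2=\sum_{a\in P}\ip{z_a}{w}=0,
\]
and so $w=0$.

\subsection{The joint extraction}\label{sub:joint}
A set $P$ will receive one term from each of the sets $P\cup\{a\}$ with $a\notin P$. Splitting these terms independently would multiply their number by $|P|$ at every step. We split them together.

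Suppose that we have $s$ scalar terms on $P$, all of height $B$, where $1\le s\le k$. Apply Theorem \ref{th:first} to each of them. For every $b\in P$, let $z_b\in\Z^{sd}$ be the concatenation of the $s$ resulting vectors with index $b$. Then $(z_b)_{b\in P}$ is one term on $P$, of dimension $sd\le kd$ and height $(k+1)\floor{B^{1/d}}$. It is null exactly when the $s$ original terms are all null. We apply \eqref{eq:child} to this one term.

For each $a$ we thus test a sum of $s$ inner products, and not each of these inner products separately. By Subsection \ref{sub:single}, these $|P|$ global tests are enough. This gives the basic step of our protocol.

\begin{theorem}\label{th:second}
Let $|P|\ge3$, $d\ge2$ and $1\le s\le k$, and put $K=2kd(k+1)^2$. With at most $sd\ceil{\log(2k)}$ bits of communication, $s$ scalar terms on $P$ of height $B\ge1$ can be replaced by $|P|$ scalar terms of height $K\floor{B^{1/d}}^2$, one on each of the sets $P\setminus\{a\}$ with $a\in P$. The new terms are all null on the players' input if and only if the old terms are all null.
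\end{theorem}

\section{The full extraction}\label{sec:full}
Set
\[
\lambda=(\log N)^{1/(k-1)}\ge1,\qquad d=\ceil{4\lambda},\qquad K=2kd(k+1)^2,
\]
and define positive integers $B_0=N$ and $B_{j+1}=K\floor{B_j^{1/d}}^2$.

\paragraph{The protocol.}
The protocol goes through the levels $j=0,1,\dots,k-2$ and maintains the following property.
\begin{quote}
At level $j$, every set $P\subseteq[k]$ of size $k-j$ carries $\max(1,j)$ scalar terms of height $B_j$. These terms are all null if and only if $x_1+\dots+x_k=N$.
\end{quote}
At level $0$ the only term is \eqref{eq:start}. If the property holds at a level $j\le k-3$, the players apply Theorem \ref{th:second} to every set of size $k-j$, in a fixed order. A set of size $k-j-1$ receives one term from each of its $j+1$ supersets of size $k-j$. The property therefore holds at level $j+1$.

At level $k-2$ each term has the form $(y_b,y_c)$ for two players $b<c$. Player $b$ writes $y_c$, and player $c$ writes one bit telling whether $y_b+y_c=0$. The protocol accepts if all these tests succeed. It is correct by the property above.

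\paragraph{The cost.}
We have $\log B_{j+1}\le(2/d)\log B_j+\log K$ and $2/d\le1/2$. By induction,
\[
\log B_j\le(2/d)^j\log N+2\log K.
\]
Since $2/d\le1/\lambda$ and $\log N=\lambda^{k-1}$, this gives
\[
\log B_{k-2}\le\lambda+2\log K=O(\lambda\log k).
\]
Here and in the rest of this paragraph the implied constants are absolute. A term at level $k-2$ costs $\ceil{\log(2B_{k-2}+1)}+1=O(\lambda\log k)$ bits. A term at an earlier level costs at most $d\ceil{\log(2k)}=O(\lambda\log k)$ bits. The total number of terms is
\[
\sum_{j=0}^{k-2}\max(1,j)\binom kj\le1+k2^{k-1}.
\]
The players only perform integer arithmetic on numbers of $O(\log N+\log k)$ bits. We arrive at the following statement.

\begin{theorem}\label{th:full}
For all $k\ge3$ and $N\ge2$, the protocol above solves Exactly-$N$ with
\[
O\big(2^k\,k\log k\cdot(\log N)^{1/(k-1)}\big)
\]
bits of communication and $2^k(k\log N)^{O(1)}$ bit operations.
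\end{theorem}

It remains to translate this bound into the combinatorial statements of the introduction.

\begin{proof}[Proof of Theorem \ref{th:main}]
The first claim is Theorem \ref{th:full}. For the second, let $k=r+1$ and $M=rN$, and map $v\in[N]^r$ to $(v,M-\sum_iv_i)\in H_k(M)$. This map is injective. It sends the corner $\{v,v+\delta e_1,\dots,v+\delta e_r\}$ to the star with parameters $x=(v,M-\sum_iv_i-\delta)$ and $\delta$. The coloring of Proposition \ref{prop:color} thus partitions $[N]^r$ into at most $2^{D_k(M)}$ corner-free sets. We have $D_k(M)\le C_r(\log N)^{1/r}$ for a suitable $C_r$, and we take the largest of these sets.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:HJ}]
Map a word of $[k]^n$ to the point of $H_k(n)$ that counts the occurrences of each letter. A combinatorial line with $\delta\ge1$ varying positions is sent to a star with the same $\delta$. Apply Proposition \ref{prop:color} and Theorem \ref{th:full}.
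\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:removal}]
Let $k=r+1$ and $M=\floor{n/k}-1$, with $n$ large. Since $|H_k(M)|=\binom{M+r}{r}$, Proposition \ref{prop:color} and Theorem \ref{th:full} give a star-free set $S\subseteq H_k(M)$ of size at least $n^r2^{-O((\log n)^{1/r})}$. Take the vertex set $[k]\times\{0,\dots,M\}$, padded with isolated vertices. For each $x\in S$, make all the $r$-subsets of $\{(i,x_i)\mid i\in[k]\}$ edges. A point of $H_k(M)$ is determined by any $r$ of its coordinates, so each edge comes from exactly one point of $S$.

Any two vertices of a simplex lie in a common edge. Hence a simplex has the form $\{(i,x_i)\mid i\in[k]\}$ for some $x\in\{0,\dots,M\}^k$. Put $\delta=M-\sum_ix_i$. The edge omitting the $i$-th vertex can only come from $x+\delta e_i$, so all these points lie in $S$. As $S$ is star-free, $\delta=0$ and $x\in S$. Each edge therefore lies in exactly one simplex.
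\end{proof}

\section{A joint extraction for three players}\label{sec:three}
In this section we prove Theorems \ref{th:plane} and \ref{th:groups}. The joint treatment is now applied to the digits themselves.

\subsection{Carry-free sets}
\begin{definition}
Let $G$ be a finite abelian group. A set $S\subseteq G\times G$ is \emph{carry-free of radius $\rho$} if there are an integer $d$ and maps $f_1,f_2,f_3\colon G\to\Z^d$, with values of norm at most $\rho$, such that
\[
f_1(u)+f_2(v)+f_3(u+v)=0\qquad\text{for all }(u,v)\in S,
\]
and $f_1$ is injective on the set of first coordinates of the points of $S$.
\end{definition}

The next proposition is Behrend's argument, in the form used for corners in \cite{LS,Green}.

\begin{proposition}\label{prop:sphere}
A carry-free set $S$ of radius $\rho$ has a corner-free subset of size at least $|S|/(4\rho^2+1)$.
\end{proposition}
\begin{proof}
Let $\psi(u,v)=f_1(u)-f_2(v)$. The integer $\|\psi\|^2$ takes at most $4\rho^2+1$ values. Keep the points of $S$ where it takes its most frequent value, and suppose that $(u,v)$, $(u+\delta,v)$ and $(u,v+\delta)$ are kept. Then
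\[
f_1(u+\delta)+f_2(v)=-f_3(u+v+\delta)=f_1(u)+f_2(v+\delta),
\]
so the vector $\Delta=f_1(u+\delta)-f_1(u)$ equals $f_2(v+\delta)-f_2(v)$. The values of $\psi$ at the three points are $\psi(u,v)$ and $\psi(u,v)\pm\Delta$. They have the same norm, so $\Delta=0$ by the parallelogram law. The injectivity of $f_1$ gives $\delta=0$.
\end{proof}

\subsection{The extraction}
Let $m\ge1$ and $d\ge2$ be integers, and let $p$ be a prime satisfying
\begin{equation}\tag{C}\label{eq:C}
(p/12)^{1/d}\ge4d^{3/2}\qquad\text{and}\qquad m\sqrt d\,p^{1/d}<p.
\end{equation}
We work in the group $G=\Z_m^d\times\Z_p$, which is $\Z_p$ when $m=1$. Let $\rho$ be the radius of the ball in $\R^d$ of volume $V=|G|/12$. This ball contains a cube of side $2\rho/\sqrt d$ and is contained in a cube of side $2\rho$. Hence $V^{1/d}\le2\rho\le\sqrt d\,V^{1/d}$, and \eqref{eq:C} implies
\begin{equation}\label{eq:rho}
2md^{3/2}\le\rho\le\tfrac12m\sqrt d\,p^{1/d}<p/2.
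\end{equation}
Define
\[
X=\{x\in\Z^d\mid\|x\|\le\rho\},\qquad
\mathcal T=\{(x,y,z)\in X^3\mid x+y+z=0\}.
\]

\paragraph{Counting the triples.}
Let $\xi,\eta$ be independent uniform points of the unit ball of $\R^d$, and let $\pi_d$ be the probability that $\|\xi+\eta\|\le1$. If the angle between $\eta$ and $-\xi$ is at most $60^\circ$, then
\[
\|\xi+\eta\|^2\le\|\xi\|^2+\|\eta\|^2-\|\xi\|\,\|\eta\|\le\max(\|\xi\|,\|\eta\|)^2\le1.
\]
For fixed $\xi\neq0$, the set of such $\eta$ contains a cone of height $1/2$ whose base is a $(d-1)$-dimensional ball of radius $\sqrt3/2$. The volumes $v_d$ of the unit balls satisfy $v_d\le2v_{d-1}$, and thus
\[
\pi_d\ge\frac{v_{d-1}}{2d\,v_d}\left(\frac{\sqrt3}2\right)^{d-1}\ge\frac1{4d}\left(\frac{\sqrt3}2\right)^d.
\]
By \eqref{eq:rho}, the ball of radius $\rho-\sqrt d$ has volume at least $(1-\frac1{2d})^dV\ge V/2$. If two real vectors and their sum lie in this smaller ball, rounding the two vectors to the nearest integer points gives $x,y$ with $(x,y,-x-y)\in\mathcal T$. The real pairs that round to a given integer pair form a set of volume one. Therefore
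\begin{equation}\label{eq:T}
|\mathcal T|\ge\pi_dV^2/4.
\end{equation}

\paragraph{Hashing and pruning.}
Choose $\theta\in\Z_p^d$ uniformly at random and consider the homomorphism
\[
h\colon\Z^d\to G,\qquad h(x)=\big(x\bmod m,\ \ip{\theta}{x}\bmod p\big).
\]
Call $x\in X$ \emph{isolated} if no other point of $X$ has the same image under $h$.

Fix $x\in X$. The cubes of side $m$ centered at the points of $X$ congruent to $x$ modulo $m$ have disjoint interiors and lie in the ball of radius $\rho+m\sqrt d/2$. By \eqref{eq:rho}, the number of these points is at most
\[
\left(1+\frac1{4d}\right)^d\frac V{m^d}\le\frac{2V}{m^d}=\frac p6.
\]
If $x'\ne x$ is one of them, then $x-x'$ is nonzero modulo $p$ because $2\rho<p$. So $h(x')=h(x)$ with probability $1/p$. It follows that $x$ fails to be isolated with probability at most $1/6$.

Each triple of $\mathcal T$ thus consists of isolated points with probability at least $1/2$. Fix a value of $\theta$ for which at least half of the triples have this property, and let $S$ be the set of the pairs $(h(x),h(y))$ coming from these triples $(x,y,z)$. Distinct triples give distinct pairs, because $h$ is injective on the isolated points.

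Define $f\colon G\to X$ by $f(h(x))=x$ for isolated $x$, and $f=0$ elsewhere. Since $h(z)=-h(x)-h(y)$, the maps $f_1=f_2=f$ and $f_3(g)=f(-g)$ show that $S$ is carry-free of radius $\rho$. By \eqref{eq:T} we have $|S|\ge\pi_dV^2/8=\pi_d|G|^2/1152$. The outcome of the extraction is the following.

\begin{theorem}\label{th:ball}
Let $m\ge1$ and $d\ge2$, let $p$ be a prime satisfying \eqref{eq:C}, and let $G=\Z_m^d\times\Z_p$. Then $G\times G$ has a carry-free subset of radius $\frac12m\sqrt d\,p^{1/d}$ and density at least
\[
\sigma_d=\frac1{4608\,d}\left(\frac{\sqrt3}2\right)^d.
\]
\end{theorem}

\subsection{Choice of the parameters}
\begin{proof}[Proof of Theorem \ref{th:plane}]
Let $p$ be a large prime, $m=1$ and $d=\big\lceil2\sqrt{\log p/\log(4/3)}\,\big\rceil$. Condition \eqref{eq:C} holds because $p^{1/d}=2^{\Theta(\sqrt{\log p})}$. Theorem \ref{th:ball} and Proposition \ref{prop:sphere} give a corner-free set $A\subseteq\Z_p\times\Z_p$ whose density $\mu$ satisfies
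\[
\mu\ge\frac{\sigma_d}{d\,p^{2/d}+1}
=\Omega\left(d^{-2}\,2^{-\frac d2\log\frac43-\frac2d\log p}\right)
=\Omega\left(\frac{2^{-c\sqrt{\log p}}}{\log p}\right).
\]

For the first claim, take $N/2<p\le N$ and represent $\Z_p$ by $[p]$. A corner in $[p]^2$ has $0<|\delta|<p$, so it remains a corner modulo $p$. Hence $s_2(N)\ge\mu p^2$.

For the second claim, take $2N<p\le4N$. A point is missed by $t$ independent uniform translates of $A$ with probability at most $e^{-\mu t}$, so $\Z_p\times\Z_p$ is covered by $t=O(\mu^{-1}\log p)$ translates. Let $\delta=N-x_1-x_2-x_3$ and note that $|\delta|<p$. Player 3 names a translate that contains $(x_1,x_2)$. Player 1 knows the point $(x_1+\delta,x_2)$ and player 2 knows the point $(x_1,x_2+\delta)$. Each of them tells whether this point lies in the named translate. Since the translate is corner-free, both answers are positive exactly when $\delta=0$. The cost is $\ceil{\log t}+2\le c\sqrt{\log N}+O(\log\log N)$.
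\end{proof}

\begin{proof}[Proof of Theorem \ref{th:groups}]
Fix $d\ge2$ and a prime $p$ large enough for \eqref{eq:C}. Let $S$ be the set given by Theorem \ref{th:ball}, with radius $\rho$ and maps $f_1,f_2,f_3$. By averaging, there are $\alpha,\beta\in\Z_p$ such that
\[
S'=\{(u,v)\in\Z_m^d\times\Z_m^d\mid((u,\alpha),(v,\beta))\in S\}
\]
has at least $\sigma_dm^{2d}$ elements. The maps $f_1(\cdot,\alpha)$, $f_2(\cdot,\beta)$ and $f_3(\cdot,\alpha+\beta)$ show that $S'$ is carry-free of radius $\rho$.

Let $s=\floor{n/d}$. By concatenating these maps, we see that the $s$-th Cartesian power of $S'$ is a carry-free subset of $\Z_m^{ds}\times\Z_m^{ds}$ of radius $\rho\sqrt s$. By Proposition \ref{prop:sphere} it has a corner-free subset of size at least
\[
\frac{(\sigma_dm^{2d})^s}{4\rho^2s+1}.
\]
This subset stays corner-free when $\Z_m^{ds}$ is viewed as a subgroup of $\Z_m^n$. As $n\to\infty$, the $n$-th root of the displayed quantity tends to $\sigma_d^{1/d}m^2$. Since $d$ is arbitrary and $\sigma_d^{1/d}\to\sqrt3/2$, the theorem follows.
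\end{proof}

\end{document}
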